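\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\A}{\mathcal A}
\newcommand{\Hu}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\p}{\mathcal P}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\La}{\Lambda}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\QED}{\begin{flushright}QED\end{flushright}}
\begin{document}

\centerline{\Large\bf The Prym Map of Type $E_7$ and the Moduli of Abelian Fivefolds}
\bigskip

\noindent Introduction\\
\S1. Pryms of type $E_7$\\
\S2. Dominance\\
\S3. A holomorphic $14$-form\\
\S4. The lines\\
\S5. Fibers of $\p:\Hu\to\A$\\
\S6. Other dimensions
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

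The Prym map of type $E_7$,
$$\p:\Hu\to\A,$$
is defined on the Hurwitz space $\Hu$ of $W(E_7)$-covers of $\PP^1$ with $18$ branch points, where the monodromy is a reflection at $17$ of the points and is $-1$ at the last one, $t$. To such a cover it assigns the part of its Jacobian belonging to the reflection representation. This is an abelian fivefold with a polarization of type $(1,1,2,2,2)$, and $\A$ is the moduli space of all such fivefolds. By duality [BL], $\A$ is also the moduli space for type $(1,1,1,2,2)$. Both $\Hu$ and $\A$ have dimension $15$. In this paper we determine the general fiber of $\p$, and with it the birational structure of $\A$.

\st{Theorem A.} {\it The general abelian fivefold of type $(1,1,2,2,2)$ is the Prym of exactly one cover in $\Hu$.}

Thus $\p$ maps one component of $\Hu$ birationally onto $\A$, as the Torelli map does in genus $2$ and $3$. For principal polarizations in higher dimension, the known presentations of the general abelian variety by curves are not unique. The fibers of the classical Prym map over $\A_4$ are surfaces, and over $\A_5$ they consist of $27$ points permuted by $W(E_6)$ ([DS], [D2]). Over $\A_6$ there is a generically finite map from a space of $W(E_6)$-covers [ADFIO].

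Since $-1$ is central, the point $t$ can move while the quotient cover, with group $W(E_7)/\pm1=Sp_6(\FF_2)$, stays fixed. This rules $\A$ by rational curves, which we call lines. The base of the ruling is a component $\Y_0$ of the Hurwitz space of $Sp_6(\FF_2)$-covers with $17$ branch points.

\st{Theorem B.} {\it $\A$ is birational to $\PP^1\times\Y_0$. All plurigenera of the $14$-fold $\Y_0$ are equal to $1$. In particular $\A$ is ruled, but it is neither unirational nor rationally connected, and the only rational curve through a very general point of $\A$ is the line.}

For comparison, $\A_g$ is unirational for $g\le5$ (see [D1] for $g=5$) and is not uniruled for $g\ge6$ ([M], [DSS]). In the non-principal case, Pryms of ramified double covers give unirationality in dimension $4$ for type $(1,2,2,2)$ [BCV], but they have too few moduli in dimension $5$. We know of no earlier example of a Siegel modular variety which is uniruled without being rationally connected. The phenomenon also occurs for principal polarizations with a small level structure:

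\st{Corollary C.} {\it The moduli space of principally polarized abelian fivefolds with an isotropic subgroup of rank $2$ of their points of order $2$ is uniruled and not unirational.}

The proof plays the lattice $E_7$ against $E_8$. A degeneration shows that $\p$ is dominant (\S2), so the lines cover $\A$. A theta series of $E_8$ gives a holomorphic $14$-form on a smooth projective model of $\A$ (\S3). The lines must be tangent to the kernel of this form, so only one passes through a general point. Finally, a formula for the Jacobian determinant of $\p$ (\S4) shows that the line determines the cover.

Several of the tools are taken from earlier work. Pryms of Weyl group covers are due to Kanev [K] and Donagi [D3]. Testing dominance at a maximally degenerate cover is the method of [ADFIO]. The family over a line is an instance of Katz's middle convolution [Ka]. Forms of degree one less than the dimension were constructed from harmonic theta series by Freitag [F1], on $\A_g$ for $g\equiv1$ mod $8$, $g\ge17$. Theta series of chains of lattices, as modular forms for paramodular groups, were introduced by B\"ocherer and Schulze-Pillot [BS].

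\section*{Notation}

\begin{tabbing}
xxxxxxxxxxx \=\kill
$\La,\La^\vee$: \> the root and weight lattices of $E_7$, with positive definite form $(\ ,\ )$.\\
$W$: \> the Weyl group; $s_\alpha$ is the reflection in the root $\alpha$.\\
$D$: \> ${\rm diag}(d_1,\dots,d_5)={\rm diag}(1,1,2,2,2)$.\\
$\Sg_g$: \> Siegel space; $Z\in\Sg_5$ represents $\CC^5/(\ZZ^5+ZD\ZZ^5)$.\\
$\Gamma$: \> the paramodular subgroup of $Sp_{10}(\QQ)$ with $\A=\Gamma\backslash\Sg_5$.\\
$J$: \> the matrix automorphy factor $J(g,Z)$, so that $d(gZ)={}^tJ^{-1}\,dZ\,J^{-1}$.\\
${\rm vol}$: \> the form $\bigwedge_{i\le j}dZ_{ij}$; it satisfies $g^*{\rm vol}=(\det J)^{-6}\,{\rm vol}$.
\end{tabbing}

All varieties are complex. Plurigenera are those of a smooth projective model.

\section{Pryms of type $E_7$}

\subsection{The covers}

Recall that $W=W^+\times\{\pm1\}$, where $W^+$ is the subgroup of determinant $1$. The action on $\La/2\La^\vee\approx\FF_2^6$ identifies $W^+$ with $Sp_6(\FF_2)$, and the elements $-s_\alpha$ with the $63$ transvections.

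Let $\Y$ be the Hurwitz space of pairs $y=(B,\bar\rho)$, where $B=\{b_1,\dots,b_{17}\}\subset\PP^1$ and
$$\bar\rho:\pi_1(\PP^1\setminus B)\to W^+$$
is a surjection whose local monodromies are transvections. Pairs are taken up to projectivities and conjugation. Each component of $\Y$ has dimension $14$.

For $t\notin B$, let $\chi_t$ be the character of the double cover branched at the $18$ points $B\cup\{t\}$, and put $\rho=\bar\rho\cdot\chi_t$. This is a surjection onto $W$, with a reflection at each $b_i$ and $-1$ at $t$. Every such surjection arises in this way from a unique $\bar\rho$. So $\Hu$ is the space of pairs $(y,t)$.

Over the dense open subset of $\Y$ where $B$ has no symmetries, $\Hu$ is the complement, in a conic bundle, of a multisection of degree $17$. Since $17$ is odd, we have:

\st{(1.1)} Each component of $\Hu$ is birational, over the corresponding component $\Y'$ of $\Y$, to $\PP^1\times\Y'$.

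\subsection{The polarization}

Fix $(y,t)$. Let $X\to\PP^1$ be the Galois cover given by $\rho$, and let $j:U\hookrightarrow\PP^1$ be the complement of $B\cup\{t\}$. Through $\rho$ we regard $\La$ as a local system on $U$. The space
$$H_\QQ:=H^1(\PP^1,j_*\La_\QQ)=(H^1(X,\QQ)\otimes\La)^W$$
is a Hodge structure of weight $1$ and dimension $17+7-2\cdot7=10$. Its subspace $H^{1,0}$ consists of the square integrable holomorphic $1$-forms on $U$ with values in $\La_\CC$. Cup product on $\PP^1$, combined with $(\ ,\ )$, gives a polarization $\langle\ ,\ \rangle$. This is integral on the lattice
$$H:={\rm Image}\,(H^1_c(U,\La)\to H_\QQ).$$
We define the Prym to be $\p(y,t):=H_\CC/(H^{1,0}+H)$. Let $H^\vee\supset H$ be the dual lattice.

\st{Proposition 1.2} {\it Restriction to a small loop around $t$ gives an isomorphism
$$H^\vee/H\approx\La/2\La^\vee .$$
Hence the polarization has type $(1,1,2,2,2)$. For fixed $y$ and varying $t$, its kernel is the local system $\bar\rho$ on $\PP^1\setminus B$.}

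\st{Proof.} Choose standard loops $\gamma_i$ around $b_i$ and $\gamma_0$ around $t$, with $\gamma_1\cdots\gamma_{17}\gamma_0=1$. Write $\rho(\gamma_i)=s_i=s_{r_i}$. The group $W$ is generated by $s_1,\dots,s_{16}$ and $-1$. So the lattice spanned by $r_1,\dots,r_{16}$ is $W$-invariant, and therefore equals $\La$.

By Poincar\'e duality, $H^\vee$ consists of the classes of $\La^\vee$-valued cocycles $c$ which are rationally trivial on each loop. There is no condition at $\gamma_0$. Roots are primitive in $\La^\vee$, so the other conditions read
$$c(\gamma_i)=n_ir_i,\qquad n_i\in\ZZ,\qquad 1\le i\le17 .$$
The $n_i$ are arbitrary, since $\pi_1(U)$ is free on these $17$ loops. We have
$$c(\gamma_1\cdots\gamma_k)=\sum_{i\le k}n_i\,s_1\cdots s_{i-1}r_i .\leqno{\bf(1.2.1)}$$
The vectors $s_1\cdots s_{i-1}r_i$ are unitriangular combinations of the $r_i$. Hence (1.2.1) ranges over $\La$ for $k=16$ and for $k=17$. For $k=17$ it equals $c(\gamma_0^{-1})=c(\gamma_0)$.

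The coboundary of $\lambda\in\La_\QQ$ has integral $n_i$ exactly when $\lambda\in\La^\vee$, and its value at $\gamma_0$ is $-2\lambda$. So $c\mapsto c(\gamma_0)$ induces a surjection $H^\vee\to\La/2\La^\vee$.

The sublattice $H$ consists of the classes of $\La$-valued cocycles which are integrally trivial on each loop. Since $(s_i-1)\La=\ZZ r_i$, these are the cocycles above with $c(\gamma_0)\in2\La$. Modulo coboundaries, this is the kernel of our surjection. The last assertion follows because $\chi_t$ acts trivially on $\La/2\La^\vee$.
\QED

\subsection{Monodromy}

\st{Lemma 1.3} {\it Let $\gamma\subset U$ be a simple closed curve with $\rho(\gamma)^2=1$, and let ${\rm pr}$ be orthogonal projection to the fixed space of $\rho(\gamma)$. The square of the Dehn twist along $\gamma$ acts on $H_\QQ$ as $1+N$, where
$$\langle Nc,c\rangle=\pm2\,|{\rm pr}\ c(\gamma)|^2 .$$}
The sign depends only on orientation conventions.

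\st{Proof.} The squared twist fixes the loops on one side of $\gamma$, and conjugates a loop $h$ on the other side by $\gamma^2$. This preserves $\rho$, and adds $(1-\rho(h))u$ to $c(h)$, where $u=c(\gamma^2)=2\,{\rm pr}\ c(\gamma)$. Thus $Nc$ is Poincar\'e dual to the twisted cycle $\pm\gamma\otimes u$. Its pairing with $c$ is $\pm(u,c(\gamma))$.
\QED

\st{Lemma 1.4} {\it When $t$ goes once around a point of $B$, the monodromy of $H$ is, up to $\pm1$,
$$c\mapsto c\pm\tfrac12\langle\delta,c\rangle\,\delta,$$
where $\delta\in H$ is primitive and $\langle\delta,H\rangle=2\ZZ$. This generates the group of transvections along $\delta$ which preserve $H$, and it acts trivially on $H/2H^\vee$.}

\st{Proof.} We can choose the loops so that the motion is the Dehn twist along $\gamma=\gamma_{17}\gamma_0$. Put $r=r_{17}$. Then $\rho(\gamma)=-s_r$, with fixed space $\QQ r$. Set
$$\ell(c):=(c(\gamma),r)=-(c(\gamma_1\cdots\gamma_{16}),r)=2n_{17}-(c(\gamma_0),r).$$
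The middle expression and (1.2.1) give $\ell(H^\vee)=\ZZ$. The last one gives $\ell(H)\subset2\ZZ$, with equality since $2H^\vee\subset H$. So $\ell=\langle\delta,\cdot\,\rangle$ with $\delta$ as stated.

The twist fixes $\gamma_1,\dots,\gamma_{16}$, conjugates $\gamma_{17}$ by $\gamma$, and preserves $\rho$. Since
$$c(\gamma\gamma_{17}\gamma^{-1})=-s_rc(\gamma_{17})+(1-s_r)c(\gamma)=c(\gamma_{17})+\ell(c)\,r,$$
it has the form $c\mapsto c+\ell(c)\kappa$, where $\kappa$ is the cocycle with $(n_i)=(0,\dots,0,1)$. Note that $\ell(\kappa)=0$. Lemma 1.3 gives $2\ell(c)\langle\kappa,c\rangle=\pm\ell(c)^2$, so $\kappa=\pm\delta/2$. The final assertions follow from $\langle\delta,H\rangle=2\ZZ$, which also says that $\delta\in2H^\vee$.
\QED

\section{Dominance}

We work with an explicit model of $\La$. Take orthogonal vectors $\alpha_1,\dots,\alpha_7$ of norm $2$, and put $\beta_j=\frac12\sum_l m_{jl}\alpha_l$, where
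$$(m_{jl})=\left(\begin{array}{rrrrrrr}
1&1&0&0&1&1&0\\
1&1&1&1&0&0&0\\
1&0&1&0&-1&0&1\\
0&1&0&-1&-1&0&1\\
0&1&-1&0&0&-1&1\end{array}\right).$$
Modulo $2$ the rows span the simplex code, which has seven non-zero words, all of weight $4$. So the $\alpha_l$ and $\beta_j$ span a lattice of type $E_7$. Its roots are the $\pm\alpha_l$ and the $112$ vectors $\frac12\sum\pm\alpha_l$ supported on these words.

The reflections in the $\alpha_l$ and $\beta_j$ generate $W$. Indeed, the $s_{\alpha_l}$ give all sign changes, and from the roots supported on two different words we obtain, by reflection, roots supported on their sum. Also $s_{\alpha_1}\cdots s_{\alpha_7}=-1$. Hence the sequence of local monodromies
$$s_{\beta_1},s_{\beta_1},\ \dots,\ s_{\beta_5},s_{\beta_5},\ \ s_{\alpha_1},\dots,s_{\alpha_7},\ \ -1$$
defines covers in $\Hu$. Let $\Hu_0\to\Y_0$ be the component containing them.

\st{Theorem 2.1} {\it The map $\p:\Hu_0\to\A$ is dominant.}

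\st{Proof.} The $18$ punctures are arranged as five pairs, seven single points, and $t$. Consider the following $15$ disjoint simple closed curves:
\begin{itemize}
\item one around the $j$-th pair, for $1\le j\le5$;
\item one around the first $k$ pairs, for $2\le k\le5$;
\item one around all the pairs and the first $i$ single points, for $1\le i\le6$.
\end{itemize}
On the curve around the $j$-th pair a cocycle has the value $\xi_j\beta_j$, where $\xi_j=n_{2j-1}-n_{2j}$. The $\xi_j$ are independent linear forms on $H_\QQ$. They are dual to disjoint cycles, which therefore span a Lagrangian subspace.

Put $v_k=\sum_{j\le k}\xi_j\beta_j$ and $\ell_l=(v_5,\alpha_l)$. Up to non-zero constants, the quadratic forms that Lemma 1.3 assigns to our curves are
$$\xi_j^2,\qquad |v_k|^2,\qquad \sum_{l>i}\ell_l^2 .$$
We claim that they span all quadratic forms in $\xi_1,\dots,\xi_5$.

We have $(\beta_j,\beta_{j+1})=1$, and the other products of distinct $\beta$'s vanish. So the first two groups give all the $\xi_j^2$ and $\xi_j\xi_{j+1}$. The last group, together with $2|v_5|^2=\sum\ell_l^2$, gives each $\ell_l^2$. Now
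$$\begin{array}{lll}
\ell_1=\xi_1+\xi_2+\xi_3,\quad&\ell_4=\xi_2-\xi_4,&\ell_6=\xi_1-\xi_5,\\
\ell_7=\xi_3+\xi_4+\xi_5,&\ell_5=\xi_1-\xi_3-\xi_4,\quad&\ell_3=\xi_2+\xi_3-\xi_5 .
\end{array}$$
Their squares, taken in this order, supply the six missing monomials
$$\xi_1\xi_3,\quad\xi_2\xi_4,\quad\xi_1\xi_5,\quad\xi_3\xi_5,\quad\xi_1\xi_4,\quad\xi_2\xi_5 .$$
This proves the claim.

Pinching the $15$ curves gives a point of $\overline{\mathcal M}_{0,18}$, with local coordinates $q_e=\exp(2\pi iu_e)$. The shift $u_e\mapsto u_e+2$ is the squared Dehn twist along the $e$-th curve. Take period matrices with respect to our Lagrangian subspace. The nilpotent orbit theorem [S] gives
$$Z=\tfrac12\sum_eu_eN_e+\bigl(\mbox{a holomorphic function of the }q_e^{1/2}\bigr),$$
where the symmetric matrices $N_e$ are those of the $15$ quadratic forms above. As all $q_e\to0$, the derivatives $\partial Z/\partial u_e$ tend to the independent matrices $N_e/2$. So $d\p$ has rank $15$ somewhere.
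\QED

\section{A holomorphic $14$-form}

\subsection{The paramodular group}

The group $\Gamma$ is the automorphism group of a symplectic lattice with basis $e_j,f_j$ and $\langle e_j,f_j\rangle=d_j$. It contains two kinds of simple elements:
\begin{itemize}
\item the translations $Z\mapsto Z+S$, for symmetric $S$ with $\min(d_i,d_j)S_{ij}\in\ZZ$;
\item the inversions $\iota_j:e_j\mapsto f_j\mapsto-e_j$, which fix the other basis vectors.
\end{itemize}
The following is classical, and we include the short proof.

\st{Lemma 3.1} {\it These elements generate $\Gamma$.}

\st{Proof.} We use induction on the rank, allowing any increasing sequence of $1$'s and $2$'s as the $d_j$. After rescaling the form we may take $d_1=1$.

Our elements generate $SL_2(\ZZ)$ on each plane $\ZZ e_j+\ZZ f_j$. So, given $g\in\Gamma$, we can arrange that $ge_1=\sum a_je_j$. The $a_j$ are coprime, and some $a_j$ with $d_j=1$ is odd. Conjugating translations by inversions, we obtain the moves
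$$a_j\mapsto a_j\pm a_i\quad(d_i\le d_j),\qquad\qquad a_i\mapsto a_i\pm2a_j\quad(d_i<d_j).$$
Euclid's algorithm within each of the two blocks leaves at most two non-zero entries, $a$ and $b$, with $a$ odd. The moves $a\mapsto a\pm2b$ and $b\mapsto b\pm a$ then lead to $(\pm1,0)$. So we may assume $ge_1=e_1$.

The translations supported on the first row and column, and their conjugates by the $\iota_j$ with $j>1$, fix $e_1$. They allow us to remove all other coefficients from $gf_1$, so that $gf_1=f_1$. Now pass to the orthogonal complement.
\QED

\subsection{The theta series}

Let $\RR^8$ have an orthonormal basis $\varepsilon_p$ indexed by $p\in\FF_2^3$. We use two standard models of $E_8$, the second one rescaled:
$$L=\tfrac1{\sqrt2}\,\{x\in\ZZ^8\ |\ x\bmod2\mbox{ is an affine function on }\FF_2^3\},$$
$$M=\sqrt2\,\bigl(D_8\cup(D_8+(\tfrac12,\dots,\tfrac12))\bigr).$$
Here $D_8\subset\ZZ^8$ consists of the vectors with even sum. Then $M\subset L$. Put $L_1=L_2=L$ and $L_3=L_4=L_5=M$, so that $L_j$ is even and unimodular for the form $(\ ,\ )/d_j$.

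An element $u\in\bigwedge^4\RR^8$ has coordinates $u_I$, indexed by the $4$-element subsets $I\subset\FF_2^3$. Fourteen of these subsets are affine planes. Define
$$Q(u,u'):=5\sum_{I\ {\rm a\ plane}}u_Iu'_I\ -\sum_{{\rm all}\ I}u_Iu'_I .$$
A $3$-element subset lies in five sets $I$, of which exactly one is a plane. Therefore
$$\sum_pQ(\varepsilon_p\wedge w,\varepsilon_p\wedge w')=0\qquad\mbox{for all }w,w'\in\textstyle\bigwedge^3\RR^8 .\leqno{\bf(3.2)}$$

For $x=(x_1,\dots,x_5)\in(\RR^8)^5$, let $x^{(i)}$ be the wedge product of the $x_k$ with $k\ne i$. Let $P(x)$ be the symmetric matrix with entries
$$P(x)_{ij}=(-1)^{i+j}Q(x^{(i)},x^{(j)}).$$
For $A\in GL_5$ we have $P(xA)=(\det A)^2A^{-1}P(x)\,{}^tA^{-1}$.

The polynomial $P$ is pluriharmonic, that is, it is killed by all the operators $\sum_p\partial^2/\partial x_{pk}\partial x_{pl}$. The terms in which both derivatives fall on the same wedge product vanish because that product is multilinear and alternating. The remaining terms vanish by (3.2). Set
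$$\theta(Z):=\sum_{x_j\in L_j}P(x)\exp\Bigl(\pi i\sum_{k,l}(x_k,x_l)Z_{kl}\Bigr).$$

\st{Lemma 3.3} {\it For $g\in\Gamma$ we have $\theta(gZ)=(\det J)^6\ {}^tJ^{-1}\,\theta(Z)\,J^{-1}$.}

\st{Proof.} We use the Weil representation of $Sp_{10}(\RR)$ on functions on $(\RR^8)^5$. For pluriharmonic $P$, the functions $P(x)\exp(\pi i\sum(x_k,x_l)Z_{kl})$ transform under it with the automorphy factor $\det^4$ times the representation of $GL_5$ carried by $P$ [KV]. This is the factor in the statement. So it suffices to see that summation over $\prod L_j$ is invariant under the generators of Lemma 3.1.

A translation acts by multiplication by $\exp(\pi i\sum S_{kl}(x_k,x_l))$, which equals $1$ on $\prod L_j$. The inversion $\iota_j$ acts as the unitary Fourier transform in $x_j$ for the form $(\ ,\ )/d_j$; no root of unity occurs, as the dimension is $8$. Since $L_j$ is self-dual for this form, invariance is Poisson's formula.
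\QED

\subsection{A Fourier coefficient}

\st{Lemma 3.4} $\theta\ne0$.

\st{Proof.} Let $R$ be the root lattice $D_4$, and let $R'=2R^\vee$, so that $2R\subset R'\subset R$. The group $R'/2R$ has three non-zero classes. Each of them contains four orthogonal vectors $u_1,\dots,u_4$ of norm $4$, and $\frac12\sum u_k\in R'$.

Choose a basis of $R$ whose last two vectors generate $R'/2R$, and let $T$ be its Gram matrix. We look at the $(5,5)$ entry of the Fourier coefficient of $\theta$ at $T\oplus0$. It is a sum over the isometric embeddings $R\hookrightarrow L$ which carry $R'$ into $M$. Each contributes $Q(u,u)$, where $u$ is the wedge product of the basis.

Such embeddings exist. For a plane $I$, the lattice $L\cap\RR^I$ is of type $D_4$, and its vectors of norm $4$ are the $\sqrt2(\pm\varepsilon_p\pm\varepsilon_q)\in M$. We show that every embedding makes a positive contribution.

The homomorphism $R'\to M/\sqrt2D_8=\ZZ/2\ZZ$ kills $2R$, since $2L\subset\sqrt2D_8$. So it kills one of the three classes. For that class,
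$$u_k=\sqrt2(\pm\varepsilon_{p_k}\pm\varepsilon_{q_k}),\qquad 1\le k\le4 .$$
These vectors are congruent modulo $2L$. Hence two of the supports $\{p_k,q_k\}$ either coincide or together form a plane. In other words, $a=p_k+q_k$ is independent of $k$, and the supports are among the four cosets of $\{0,a\}$.

The coordinates of $\frac1{2\sqrt2}\sum u_k$ are $\pm\frac12$ on a coset which occurs exactly once as a support, and are integers on the other cosets. They are all congruent modulo $\ZZ$, because $\frac12\sum u_k\in M$. This leaves two cases.
\begin{itemize}
\item Two cosets occur twice each. Their union is a plane $I$, and $u$ has the single coordinate $u_I$. So $Q(u,u)=4|u|^2$.
\item Each coset occurs once. Then $u$ has $16$ non-zero coordinates, of equal size, indexed by the transversals of the four cosets. Eight transversals are planes, namely the planes not invariant under translation by $a$. So $Q(u,u)=\frac32|u|^2$.
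\end{itemize}
\QED

\st{Theorem 3.5} {\it Every smooth projective model of $\A$ carries a non-zero holomorphic $14$-form $\omega$.}

\st{Proof.} Let $\omega$ be the contraction of ${\rm vol}$ with the vector field $\sum_{i\le j}\theta_{ij}\,\partial/\partial Z_{ij}$. It is $\Gamma$-invariant by Lemma 3.3, and non-zero by Lemma 3.4.

We now apply the theorem of Freitag and Pommerening ([FP], [P]). It says that, for $g\ge2$ and an arithmetic group $\Gamma$, a $\Gamma$-invariant holomorphic form on $\Sg_g$ of degree less than $g(g+1)/2$ is holomorphic on every smooth projective model of $\Gamma\backslash\Sg_g$.
\QED

\section{The lines}

Let $\A'$ be the partial compactification of $\A$ by degenerations of rank one, as in [M]. We recall its charts. At the cusp given by a vector $\delta$, use a rational symplectic basis with $e_5=\delta$. The transvections along $\delta$ in $\Gamma$ are generated by some $Z_{55}\mapsto Z_{55}+n$, $n>0$. The chart has the coordinates
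$$(Z_{ij})_{(i,j)\ne(5,5)}\in\Sg_4\times\CC^4,\qquad q=\exp(2\pi iZ_{55}/n),$$
and the boundary is $q=0$. At interior points the chart is $\Sg_5$ itself.

Locally $\A'$ is the quotient of a chart by a finite group whose fixed loci have codimension at least $2$. In the interior the codimension is at least $4$. At the boundary, an element of $\Gamma$ acting trivially on $\Sg_4\times\CC^4$ is, up to sign, a transvection along $\delta$, so it acts trivially on the chart.

By Lemma 1.4 and the nilpotent orbit theorem, $\p$ extends across the divisors $t=b_i$ as a holomorphic map to these charts, with
$$q=(t-b_i)\cdot\mbox{unit}.$$
For each $y$ we thus get a map $f_y:\PP^1\to\A'$, $t\mapsto\p(y,t)$. Its image is the \emph{line} of $y$.

Let $y$ vary in a small ball in $\Y$, with volume form $dy$. Choose a coordinate $z$ on $\PP^1$ in which all $b_i(y)$ are finite. Let $\varphi_1,\dots,\varphi_5$ be a basis of $H^{1,0}$ at $(y,\infty)$, depending holomorphically on $y$. For finite $t$, the forms
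$$\varphi_k/\sqrt{z-t}$$
have the monodromy of $(y,t)$ and are square integrable. So they form a basis of $H^{1,0}$ at $(y,t)$. Let $\Omega(y,t)\ne0$ be the determinant of their periods on $e_1,\dots,e_5$. A change of symplectic basis multiplies $\Omega$ by $\det J$, and a change of square root multiplies it by $-1$.

\st{Theorem 4.1} {\it There is a holomorphic function $c(y)$ such that
$$\Omega^6\cdot\p^*{\rm vol}=c(y)\,\frac{dt\wedge dy}{(t-b_1)\cdots(t-b_{17})}.$$
If $c(y)\ne0$, then at every point $(y,t)$, $t\in\PP^1$, the map $\p$ is a local isomorphism to a chart of $\A'$. Moreover $\Omega$ is then a unit at $t=b_i$, when computed in the basis used for the chart.}

\st{Proof.} The left side does not depend on the choices. So it is a single-valued holomorphic $15$-form where $t\notin B\cup\{\infty\}$.

Near $t=b_i$, the cycles $e_1,\dots,e_5$ are invariant, so $\Omega$ is single-valued. Since $\varphi_k=O(|z-b_i|^{-1/2})\,dz$, the squared $L^2$ norm of $\varphi_k/\sqrt{z-t}$ is $O(|\log|t-b_i||)$. The Gram determinant of these forms is a constant times $|\Omega|^2\det{\rm Im}\,Z$, and $\det{\rm Im}\,Z$ is bounded away from $0$. Hence $\Omega$ grows at most like a power of the logarithm, and extends holomorphically across $t=b_i$. As $dZ_{55}$ is a constant multiple of $dq/q$, our form has at most a simple pole there.

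Near $t=\infty$, the forms $\varphi_k/\sqrt{1-z/t}$ are a basis of $H^{1,0}$ depending holomorphically on $1/t$. So
$$\Omega=t^{-5/2}\cdot\mbox{unit}.\leqno{\bf(4.1.1)}$$
The form $\p^*{\rm vol}$ is holomorphic at $t=\infty$. Hence the coefficient of $dt\wedge dy$ in our form is $O(t^{-15}\cdot t^{-2})$.

A function of $t$ with at most simple poles at the $17$ points $b_i$, which is $O(t^{-17})$ at infinity, is a constant multiple of $1/\prod(t-b_i)$. This gives the formula. If $c(y)\ne0$, all the orders just estimated are exact. So the Jacobian determinant of the map to the chart never vanishes, and neither does $\Omega$ at $t=b_i$.
\QED

\st{Corollary 4.2} {\it Let $\Hu'\to\Y'$ be a component of $\Hu$ which dominates $\A$. For general $y\in\Y'$, the map $f_y$ is birational onto its image.}

\st{Proof.} Dominance means that $c$ is not identically zero. Where $c\ne0$, the inverse image of the fixed loci in the charts has codimension at least $2$, by Theorem 4.1. It therefore misses $\{y\}\times\PP^1$ for general $y$. Then $f_y$ is an immersion of $\PP^1$ into the smooth locus of $\A'$. The induced map to the normalization of the image is unramified, so it has degree $1$ by Hurwitz' formula.
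\QED

\section{Fibers of $\p:\Hu\to\A$}

\subsection{The general fiber}

Let $\Hu'\to\Y'$ be a component which dominates $\A$. By Theorem 3.5, $\p^*\omega$ is a non-zero holomorphic form on any smooth projective model of $\Hu'$. By (1.1) we can take this model to be the product of $\PP^1$ with a model of $\Y'$. It follows that
$$\p^*\omega={\rm pr}^*\eta,\leqno{\bf(5.1)}$$
where ${\rm pr}$ is the projection to $\Y'$ and $\eta$ is a non-zero holomorphic $14$-form on the model of $\Y'$.

\st{(5.2) Proof of Theorem A.} The map $\p$ is algebraic, and Theorem 2.1 shows that its general fiber is finite and non-empty. To count its points we may discard any subset of measure zero in $\A$.

Suppose that $(y,t)$ and $(y',t')$ map to a general point $A\in\A$. Both lie in dominant components. Wherever $\omega\ne0$, its kernel is a field of tangent directions on the $15$-fold $\A$. By (5.1), the curves $f_y$ and $f_{y'}$ are integral curves of this field. They both pass through $A$, so they have the same image.

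By Corollary 4.2, each of them is the normalization of that image. Hence $f_y=f_{y'}\circ\sigma$ for an automorphism $\sigma$ of $\PP^1$. We have $\sigma(B)=B'$, since these sets are the inverse images of the boundary. Also $\sigma(t)=t'$, since for general $t$ the image curve is smooth at $f_y(t)$.

On the open subset of $\A$ where the only automorphisms are $\pm1$, the kernel of the polarization is a local system of $\FF_2$-vector spaces. By Proposition 1.2, its pullbacks under $f_y$ and $f_{y'}$ are $\bar\rho$ and $\bar\rho'$. So $\sigma$ identifies these two local systems. The identification preserves the symplectic forms, because $Sp_6(\FF_2)$ has only one invariant symplectic form. Thus $(y,t)$ and $(y',t')$ are the same point of $\Hu$.
\QED

\subsection{The base of the ruling}

We need two standard facts. The first is Koecher's principle: a holomorphic modular form for $\Gamma$, scalar or vector-valued, is holomorphic at $q=0$ in every chart, and a $\Gamma$-invariant holomorphic function is constant. The second is that every effective divisor on $\A$ has a positive multiple which is the divisor of a scalar modular form. This is a consequence of Borel's theorem that $H^1(\Gamma,\QQ)=0$ and $H^2(\Gamma,\QQ)=\QQ$; see [B], [F2].

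\st{Lemma 5.3} {\it The form $\omega$ does not vanish along any divisor in $\Sg_5$.}

\st{Proof.} Let $\Delta$ be the divisorial part of the zero scheme of $\theta$. Write $m\Delta={\rm div}\,F$, where $m>0$ and $F$ is a modular form of even weight $k$. Then $\theta^{\otimes m}/F$ is a holomorphic vector-valued modular form.

Take $y\in\Y_0$ with $c(y)\ne0$ and $\eta(y)\ne0$. We claim that $F$ has no zero on the line of $y$.

At the interior points of the line, $\omega\ne0$ by (5.1), so $F\ne0$. Now consider $t=b_i$. The divisor $t=b_i$ is \'etale over $\Y_0$, and $\p$ identifies it locally with $q=0$. So (5.1) shows that the restriction of $\omega$ to $q=0$ is non-zero at our point. In the chart, this restriction is
$$\pm\,\theta_{55}\bigwedge_{(i,j)\ne(5,5)}dZ_{ij}.$$
Hence $\theta\ne0$ at the point. Since $\theta^{\otimes m}/F$ is holomorphic there by Koecher's principle, $F\ne0$ as well. This proves the claim.

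By Theorem 4.1, $F(Z)\,\Omega^{-k}$ is then a single-valued entire function of $t$ without zeros. By (4.1.1) it equals $t^{5k/2}$ times a unit at infinity. So $k=0$, the form $F$ is constant, and $\Delta=0$.
\QED

\st{(5.4) Proof of Theorem B.} By Theorems A and 2.1, and by (1.1), $\A$ is birational to $\PP^1\times\Y_0$. The powers of $\eta$ show that each plurigenus of $\Y_0$ is at least $1$.

Let $h\eta^m$ be any holomorphic $m$-canonical form on a smooth projective model of $\Y_0$, where $h$ is a rational function. Its pullback $h\,\omega^{\otimes m}$ is a holomorphic tensor on the smooth locus of $\A$. By Lemma 5.3, $h$ has no poles on $\A$, so it is constant. All plurigenera are therefore equal to $1$.

In particular $\Y_0$ is not uniruled. So every rational curve through a very general point of $\A$ is contracted by the map to $\Y_0$, and $\A$ is neither rationally connected nor unirational.
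\QED

\subsection{Isotropic subgroups}

\st{(5.5) Proof of Corollary C.} The form $\langle\ ,\ \rangle$ makes $H/2H^\vee$ a symplectic space of dimension $4$ over $\FF_2$. Let $H'\subset H$ be the inverse image of one of its $15$ Lagrangian planes. Then $\frac12\langle\ ,\ \rangle$ is unimodular on $H'$. It defines a principally polarized fivefold, in which $H/H'$ is an isotropic subgroup of rank $2$ of the points of order $2$.

Conversely, the quotient of a principally polarized fivefold by such a subgroup has a polarization of type $(1,1,2,2,2)$, descended from twice the principal one. The two constructions are inverse to each other. So the moduli space in question is the $15$-sheeted cover of $\A$ which parametrizes Lagrangian planes in $H/2H^\vee$.

By Lemma 1.4, the local system $H/2H^\vee$ is trivial along each line. The lines therefore lift to the cover, which is thus uniruled. It is not unirational, since it dominates $\A$.
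\QED

\section{Other dimensions}

The construction of \S1 makes sense with $2g+7$ reflections in place of $17$. It gives abelian varieties of dimension $g$ and type $(1,\dots,1,2,2,2)$, depending on $2g+5$ parameters. This number equals $g(g+1)/2$ for $g=5$ and is smaller for $g\ge6$. So dimension $5$ is the last in which these covers can reach the general abelian variety.

Two questions about the base of the ruling are not settled here. We have not shown that $\Y$ is irreducible; Theorem A says only that a component other than $\Y_0$ cannot give a dominant family. Nor have we constructed a model of $\Y_0$ with trivial canonical class, which the minimal model conjectures predict in view of Theorem B.

\bigskip
\centerline{\bf REFERENCES}

\begin{list}{}{\leftmargin 55pt\labelwidth 50pt\itemsep 1pt}
\item[{[ADFIO]}] V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega, {\it The uniformization of the moduli space of principally polarized abelian 6-folds}, J. reine angew. Math. 761 (2020), 163--217.

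\item[{[BCV]}] F. Bardelli, C. Ciliberto, A. Verra, {\it Curves of minimal genus on a general abelian variety}, Compos. Math. 96 (1995), 115--147.

\item[{[BL]}] C. Birkenhake, H. Lange, {\it An isomorphism between moduli spaces of abelian varieties}, Math. Nachr. 253 (2003), 3--7.

\item[{[BS]}] S. B\"ocherer, R. Schulze-Pillot, {\it Paramodular groups and theta series}, arXiv:2011.09597.

\item[{[B]}] A. Borel, {\it Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser (1981), 21--55.

\item[{[DSS]}] M. Dittmann, R. Salvati Manni, N. Scheithauer, {\it Harmonic theta series and the Kodaira dimension of $\A_6$}, Algebra Number Theory 15 (2021), 271--285.

\item[{[D1]}] R. Donagi, {\it The unirationality of $\A_5$}, Ann. of Math. 119 (1984), 269--307.

\item[{[D2]}] R. Donagi, {\it The fibers of the Prym map}, in: Curves, Jacobians, and abelian varieties, Contemp. Math. 136 (1992), 55--125.

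\item[{[D3]}] R. Donagi, {\it Decomposition of spectral covers}, Ast\'erisque 218 (1993), 145--175.

\item[{[DS]}] R. Donagi, R. Smith, {\it The structure of the Prym map}, Acta Math. 146 (1981), 25--102.

\item[{[F1]}] E. Freitag, {\it Der K\"orper der Siegelschen Modulfunktionen}, Abh. Math. Sem. Univ. Hamburg 47 (1978), 25--41.

\item[{[F2]}] E. Freitag, {\it Die Irreduzibilit\"at der Schottkyrelation}, Arch. Math. 40 (1983), 255--259.

\item[{[FP]}] E. Freitag, K. Pommerening, {\it Regul\"are Differentialformen des K\"orpers der Siegelschen Modulfunktionen}, J. reine angew. Math. 331 (1982), 207--220.

\item[{[K]}] V. Kanev, {\it Spectral curves, simple Lie algebras, and Prym--Tjurin varieties}, Proc. Sympos. Pure Math. 49, Part 1 (1989), 627--645.

\item[{[KV]}] M. Kashiwara, M. Vergne, {\it On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978), 1--47.

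\item[{[Ka]}] N. Katz, {\it Rigid local systems}, Ann. of Math. Studies 139, Princeton (1996).

\item[{[M]}] D. Mumford, {\it On the Kodaira dimension of the Siegel modular variety}, LNM 997, Springer (1983), 348--375.

\item[{[P]}] K. Pommerening, {\it Die Fortsetzbarkeit von Differentialformen auf arithmetischen Quotienten von hermiteschen symmetrischen R\"aumen}, J. reine angew. Math. 356 (1985), 194--220.

\item[{[S]}] W. Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.
\end{list}

\end{document}
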